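# Locking of Secret Key Capacity and Distillable Key by Using Hash Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the secret key capacity with unlimited two-way public discussion can be locked: taking one bit away from the sender can lower it by an arbitrarily large amount. The same holds for the distillable key of a bipartite quantum state when one qubit is discarded. The proofs use the hash property, with the hash value given to the eavesdropper. We also obtain sources whose capacity is below an absolute constant while the Gohari–Anantharam upper bound is arbitrarily large.

## I. Introduction

Our goal is to show that two key rates are lockable: the secret key capacity of correlated sources [1], [2] and the distillable key of a quantum state [3]. A quantity is *lockable* if the loss of one bit or qubit by a legitimate party can lower it by an arbitrarily large amount.

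We start from the argument of Muramatsu and Miyake [4], who derive secrecy from decodability. By the hash property, an eavesdropper who is told the key can reproduce the source, and counting entropies then shows that she did not know the key. We give the eavesdropper a hash value that leaves her one key short of decoding. The argument of [4] shows that a long key is available when the sender holds a certain short string. Without that string, the same collision estimate lets the eavesdropper decode wherever there has been enough discussion to produce a key.

Entanglement cost and logarithmic negativity are shown to be lockable in [5], and squashed entanglement in [6]. The relative entropy of entanglement is not lockable [5]. The question for the two-way distillable key is posed in [7, Problem 25] and studied in [8], [9], where bounds on the loss are obtained in special cases. In the classical setting, giving one bit to the *eavesdropper* costs at most one bit of key [10]. The recent preprint [11] settles a different question by constructing an entangled state with no distillable key. To our knowledge, locking by the legitimate parties has remained open in both the classical and the quantum setting. We settle both cases.

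Upper bounds on the secret key capacity are developed in [12], [10], [13]. The strongest of them is due to Gohari and Anantharam [13]; see also [14]. Abin and Gohari [15] conjecture that it is not tight for a certain binary source. We show, using different sources, that it is not tight even up to a constant factor and an additive constant.

Several tools are adapted from earlier work. Our choice of the coordinates that the eavesdropper decodes is modeled on the density-restoring partition of [16]. The estimate for inner products goes back to Lindsey and to [17]. Lower bounds on the communication needed for a key appear in [18], [19], and comparison with a conditionally independent distribution appears in [20]. The quantum construction uses hidden phases as in [21], the unitary of [22], and the transposition argument of [23].

## II. Definitions and Notations

All random variables take finitely many values, and logarithms have base 2. We write $h$ for the binary entropy, $[n]\equiv\{1,\dots,n\}$, and $x_t\equiv(x_i)_{i\in t}$ for $t\subset[n]$.

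Fix integers $8\le m\le\ell$, and let $q\equiv2^\ell$ and $\mathbb F\equiv\mathrm{GF}(q)$. A basis over $\mathrm{GF}(2)$ identifies $\mathbb F$ with $\{0,1\}^\ell$. The first $r$ bits of $x\in\mathbb F$ are denoted by $[x]_r$. For $\boldsymbol a,\boldsymbol u\in\mathbb F^m$, let $\langle\boldsymbol a,\boldsymbol u\rangle\equiv\sum_j a_ju_j$.

Let $\xi$ be a tuple of field elements or bits whose length is determined by a random variable $G$. Its *deficiency* is
$$\mathrm{def}(\xi|G)\equiv \mathbb E[\text{length of }\xi\text{ in bits}]-H(\xi|G).$$
The deficiency is nonnegative and satisfies
$$\mathrm{def}(\xi,\xi'|G)=\mathrm{def}(\xi|G)+\mathrm{def}(\xi'|\xi,G),\tag{1}$$
$$\mathrm{def}(\xi|G)\le\mathrm{def}(\xi|G,G')\le\mathrm{def}(\xi|G)+H(G'|G).\tag{2}$$

We use two facts about divergence. For every event $\mathcal E$, data processing gives
$$D(P\|Q)\ge P(\mathcal E)\log\frac1{Q(\mathcal E)}-1.\tag{3}$$
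If $\xi$ and $\xi'$ are conditionally independent given $G$ under $Q$, then the chain rule gives
$$I_P(\xi;\xi'|G)\le D(P\|Q).\tag{4}$$

For an operator on a bipartite quantum system, the superscript $\Gamma$ denotes transposition of the receiver's part in the computational basis.

## III. Hash Property

A uniformly distributed $3m\times(3m+1)$ matrix $A$ over $\mathbb F$ satisfies
$$\Pr(As=As')=q^{-3m}\quad\text{for all }s\ne s'.\tag{5}$$
In the terminology of [4], this ensemble has a $(\mathbf 1,\mathbf 0)$-hash property. We need a version of the collision estimate [4, Lemma 1] for several blocks that are hashed separately.

**Lemma 1.** Let a random variable $G_0$ determine a set $t\subset[n]$ and a set $\mathcal G\subset(\mathbb F^{3m+1})^t$. Assume that, for every $t'\subset t$, at most $q^{3m|t'|}$ elements of $\mathcal G$ take any given value on $t\setminus t'$. Let $S_t$ be a random element of $\mathcal G$. Let $A_1,\dots,A_n$ be independent copies of $A$, independent of $(G_0,S_t)$. Then
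$$H\bigl(S_t\mid G_0,A^n,(A_iS_i)_{i\in t}\bigr)\le n.$$

The inner product is also a hash function. The next lemma says that a constraint on it forces mutual information unless the deficiency is large.

**Lemma 2.** Let $1\le r\le\ell$. For $i\in[N]$, let $\boldsymbol a_i,\boldsymbol u_i\in\mathbb F^m$ and $b_i,c_i\in\{0,1\}^r$ have any joint distribution such that $b_i+c_i=[\langle\boldsymbol a_i,\boldsymbol u_i\rangle]_r$ for all $i$. Then
$$I(\boldsymbol a^N,b^N;\boldsymbol u^N,c^N)\ge(r-4)N-\frac{4r}{m\ell}\,\mathrm{def}(\boldsymbol a^N,\boldsymbol u^N,b^N).$$

Both lemmas are proved in the Appendix. We also quote the hashing bound.

**Lemma 3 ([3]).** Suppose that the sender, the receiver and the eavesdropper hold independent copies of $K$, $K'$ and $E$, respectively. Here $K$ and $K'$ are classical, and $E$ is a finite classical or quantum system. Then every key rate below $H(K|E)-H(K|K')$ is achievable, with vanishing error probability and vanishing leakage in trace distance.

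## IV. Secret Key Agreement from Correlated Source Outputs

A sender, a receiver and an eavesdropper observe $n$ independent copies of $X$, $Y$ and $Z$, respectively. The sender and the receiver use private randomness and exchange finitely many public messages, collectively denoted by $F$. They output keys $M,M'\in\mathcal M_n$.

We require $\Pr(M\ne M')\to0$. We also require that the variational distance between $(M,Z^n,F)$ and a uniform key independent of $(Z^n,F)$ tends to zero. The secret key capacity $\mathrm{Cap}(X;Y\|Z)$ is the supremum of $\liminf_n\frac1n\log|\mathcal M_n|$ over such protocols. By Fano's inequality and continuity of conditional entropy, the requirements imply
$$H(M|Z^n,F)-2H(M|M')\ge(1-o(1))\log|\mathcal M_n|-O(1).\tag{6}$$

We now construct the source. Let $\boldsymbol a,\boldsymbol u,\boldsymbol a',\boldsymbol u'\in\mathbb F^m$ and $b\in\mathbb F$ be independent and uniform. Let $c\equiv b+\langle\boldsymbol a,\boldsymbol u\rangle$ and
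$$X\equiv(\boldsymbol a,b,\boldsymbol a'),\qquad Y\equiv(\boldsymbol u,c,\boldsymbol u'),\qquad W\equiv[\langle\boldsymbol a',\boldsymbol u'\rangle]_m.$$
The string $W=(W_1,\dots,W_m)$ splits $(X,Y)$ into two parts:

- $R$ consists of $W$, the symbols $a_j$ with $W_j=1$, and the symbols $u_j$ with $W_j=0$.
- $S\in\mathbb F^{3m+1}$ consists of the other symbol of each pair $(a_j,u_j)$, followed by $b,\boldsymbol a',\boldsymbol u'$.

The pairs $(R,S)$ and $(X,Y)$ determine each other. With an independent matrix $A$ as in (5), the eavesdropper observes
$$Z\equiv(R,A,AS).$$

If the sender holds $W$, she announces it, and the two parties publish the rest of $R$. This tells the eavesdropper nothing new. Both parties can then compute
$$K\equiv b+\sum_{j:W_j=0}a_ju_j=c+\sum_{j:W_j=1}a_ju_j.\tag{7}$$
Without $W$, they do not know which symbols are safe to publish.

**Theorem 1.** The above source satisfies
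$$\mathrm{Cap}(X,W;Y\|Z)\ge\ell-m-1,\tag{8}$$
$$\mathrm{Cap}(X;Y\|Z)\le2000\,\ell/m.\tag{9}$$
In particular, for $m=8000$ and every $\ell\ge4(m+2)$, there is $j\in[m]$ such that
$$\mathrm{Cap}(X,W_1,\dots,W_j;Y\|Z)-\mathrm{Cap}(X,W_1,\dots,W_{j-1};Y\|Z)\ge\frac{\ell}{16000}.\tag{10}$$

*Remark 1.* For fixed $m$, all three observations have $O(\ell)$ bits. The loss in (10) is therefore linear in the length of the observations, which is the largest possible order. The lost bit is one that the eavesdropper already knows. We have not optimized the constants.

## V. Upper Bound on Secret Key Capacity

The upper bound of [13], in the form used in [14], is
$$\mathrm{Bound}(X;Y\|Z)\equiv\inf_J\Bigl\{I(X;Y|J)+\sup_{U_1,U_2}\bigl[I(U_2;J|U_1)-I(U_2;Z|U_1)\bigr]\Bigr\}.\tag{11}$$
The infimum is over all $J$ jointly distributed with $(X,Y,Z)$. The supremum is over all Markov chains $(U_1,U_2)\leftrightarrow(X,Y)\leftrightarrow(J,Z)$.

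**Theorem 2.** The source of Section IV satisfies
$$\mathrm{Bound}(X;Y\|Z)\ge\ell-2m-1.$$
In particular, for every $m\ge8$, the choice $\ell=3m$ gives
$$\mathrm{Cap}(X;Y\|Z)\le6000,\qquad\mathrm{Bound}(X;Y\|Z)\ge m-1.$$

## VI. Secret Key Agreement from Quantum States

The sender and the receiver now share $\rho^{\otimes n}$, and the eavesdropper holds a purification. The two parties apply local instruments, exchange classical public messages, and output classical keys. The distillable key $\mathrm{Key}(\rho)$ is defined as in Section IV, with the purifying system in place of $Z^n$ and trace distance in place of variational distance.

We embed the source of Section IV in a bipartite state. Let $\widehat X\equiv(X,W)$, and let $\mu$ be the distribution of $(\widehat X,Y,Z)$. Regard $(\widehat X,Y)$ as a string of $L_0$ bits and $Z$ as a string of $L-L_0$ bits. For $\mu(z)>0$ and $\theta\in\{0,1\}^{L_0}$, let $\psi_{z,\theta}$ be the projector onto the unit vector
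$$|\psi_{z,\theta}\rangle\equiv\sum_{\widehat x,y}(-1)^{\theta\cdot(\widehat x,y)}\sqrt{\mu(\widehat x,y|z)}\;|\widehat x\rangle|y\rangle.$$

Let $d\ge2$ be a power of two, and index a basis of $\mathbb C^d$ by bit strings. On $\mathbb C^d\otimes\mathbb C^d$, define
$$U\equiv\sum_{i,j}(-1)^{i\cdot j}|ij\rangle\langle ji|,\qquad\Pi\equiv\sum_i|ii\rangle\langle ii|.$$
The operator $U$ is Hermitian, unitary and traceless. Hence
$$\sigma_\zeta\equiv\bigotimes_{j=1}^L\frac{I+(-1)^{\zeta_j}U}{d^2},\qquad\zeta\in\{0,1\}^L,$$
are states with mutually orthogonal supports. The sender holds the register $\widehat X$ and the first factor of each of these $L$ pairs. The receiver holds the rest. Define
$$\rho_z\equiv2^{-L_0}\sum_\theta\psi_{z,\theta}\otimes\sigma_{(z,\theta)},\qquad\overline\rho\equiv\sum_z\mu(z)\rho_z,$$
$$\omega\equiv I_{\widehat XY}\otimes\frac{(I+\sqrt d\,\Pi)^{\otimes L}-I}{d^{2L}}.$$
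The operator $\omega$ is diagonal and positive semidefinite, with trace
$$\eta\equiv2^{L_0}\bigl[(1+d^{-1/2})^L-1\bigr].$$
Finally, let $\rho^{(m)}\equiv(\overline\rho+\omega)/(1+\eta)$. For $0\le j<m$, obtain $\rho^{(j)}$ from $\rho^{(m)}$ by discarding the sender's qubits $W_{j+1},\dots,W_m$.

**Theorem 3.** For given $m,\ell$ and all sufficiently large $d$,
$$\mathrm{Key}(\rho^{(m)})\ge\ell-m-2,\tag{12}$$
$$\mathrm{Key}(\rho^{(0)})\le2000\,\ell/m.\tag{13}$$
In particular, for $m=8000$ and every $\ell\ge4(m+2)$, there is $j\in[m]$ such that discarding one qubit of $\rho^{(j)}$ lowers its distillable key by at least $\ell/16000$. All the states $\rho^{(j)}$ have positive partial transpose.

## VII. Proof of Theorems

### A. Proof of Theorem 1

The converse rests on the following lemma, whose proof is in the Appendix. The parameter $\lambda$ is needed only for Theorem 3.

**Lemma 4.** Take $n\ge0$ independent copies of the source of Section IV. Let $(F,M,M')$ be generated from $(X^n,Y^n)$ by a channel $\pi$. Assume that there are $\lambda\ge0$ and nonnegative functions $\alpha,\beta$ such that
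$$\pi(f,k,k'|x,y)\le2^\lambda\alpha(f,k|x)\beta(f,k'|y),\qquad\sum_{f,k,k'}\alpha(f,k|x)\beta(f,k'|y)=1\tag{14}$$
for all pairs of sequences $(x,y)$, including those of probability zero. Then
$$H(M|Z^n,F)\le2H(M|M')+\frac\ell m(1700n+100\lambda).$$

First, we prove (8) by the argument of [4]. Given $R$, the symbol $K$ in (7) is a nonzero linear function of $S$. Thus $(R,K)$ confines $S$ to a set of $q^{3m}$ elements, and Lemma 1 with $n=1$ gives $H(S|Z,K)\le1$. We also have
$$H(S|R)=H(X,Y)-H(R)\ge(4m+1)\ell-(m\ell+m).$$
The hash value $AS$ has $3m\ell$ bits, and $A$ is independent of $(R,S)$. Therefore
$$H(K|Z)=H(S|Z)-H(S|Z,K)\ge H(S|R)-3m\ell-1\ge\ell-m-1.\tag{15}$$
The discussion leading to (7) reveals only $R$, which is part of $Z$. Lemma 3 now gives (8).

Next, we prove (9). In any protocol, the probability of $(f,k,k')$ given $(x,y)$ is the product of the sender's transition probabilities and those of the receiver. Hence (14) holds with $\lambda=0$, and (9) follows from Lemma 4 and (6).

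Finally, let $m=8000$ and $\ell\ge4(m+2)$. By (8) and (9), the sum over $j\in[m]$ of the left side of (10) is at least $3\ell/4-\ell/4$. One of the terms is therefore at least $\ell/(2m)$. ∎

### B. Proof of Theorem 2

Fix any $J$. Since $R$ and $K$ are functions of $(X,Y)$, we may take $U_1\equiv R$ and $U_2\equiv K$ in (11). Then
$$I(K;J|R)-I(K;Z|R)=H(K|Z)-H(K|J,R).$$
We have
$$H(K|J,R)\le I(X;Y|J,R)\le I(X;Y|J,W)\le I(X;Y|J)+m.$$
The first inequality holds because $K$ is a function of $(X,R)$ and also of $(Y,R)$. The second holds because, given $W$, the rest of $R$ consists of a function of $X$ and a function of $Y$. The third uses $H(W)\le m$.

The expression in braces in (11) is thus at least $H(K|Z)-m$. The theorem follows from (15) and (9). ∎

### C. Proof of Theorem 3

Let $\mu_z$ be the diagonal state with entries $\mu(\widehat x,y|z)$. The next lemma is proved in the Appendix.

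**Lemma 5.**

(a) Measure the registers $\widehat X$ and $Y$ of a purification of $\overline\rho$ in the computational basis. The joint state of the outcomes and the purifying system has the form
$$\sum_{\widehat x,y,z}\mu(\widehat x,y,z)\,|\widehat x,y\rangle\langle\widehat x,y|\otimes\kappa_z$$
for some states $\kappa_z$.

(b) For every $z$ with $\mu(z)>0$, there is a state $\tau_z$ such that
$$(\rho_z+\omega)^\Gamma=\mu_z\otimes\frac I{d^{2L}}+\eta\,\tau_z.$$

Part (b) shows that every $\rho^{(j)}$ has positive partial transpose.

First, we prove (12). The parties measure $\widehat X$ and $Y$ and carry out the discussion leading to (7). Let $R$ be the transcript, let $K$ and $K'$ be their results, and let $E$ be the purifying system. For the state $\overline\rho$ we have $K=K'$. By Lemma 5(a), the system $(E,R)$ can be prepared from $Z$. Hence
$$H(K|E,R)-H(K|K')\ge H(K|Z)\ge\ell-m-1.$$

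As $d\to\infty$, the trace distance between $\rho^{(m)}$ and $\overline\rho$ tends to zero. By Uhlmann's theorem, so does the distance between suitable purifications. The modulus of continuity of a conditional entropy of $K$ depends only on the dimension $q$ of $K$ [24]. Thus the left side above changes by $o(1)$ when $\overline\rho$ is replaced by $\rho^{(m)}$. Lemma 3 gives (12).

Next, we prove (13). Write $\mathrm{tr}_W$ for discarding the sender's register $W$. The state
$$\sum_z\mu(z)\,\frac{\mathrm{tr}_W(\rho_z+\omega)}{1+\eta}\otimes|z\rangle\langle z|$$
is an extension of $\rho^{(0)}$, so the eavesdropper can produce it from her purification. Every secure sequence of protocols therefore satisfies (6) with this classical $Z^n$.

The outcome $(f,k,k')$ of a protocol corresponds to a measurement operator $\Lambda_{f,k}\otimes\Lambda'_{f,k'}$ with positive semidefinite factors. These operators sum to the identity, and so do their partial transposes. Transposing the receiver's part of both the measurement and the state leaves all probabilities unchanged. By Lemma 5(b), the distribution of $(Z^n,F,M,M')$ is therefore also produced by the following experiment.

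1. Draw $Z^n$. Independently, form $\mathcal J\subset[n]$ by including each index with probability $\varepsilon\equiv\eta/(1+\eta)$.
2. For $i\notin\mathcal J$, draw $(X_i,Y_i)$ given $Z_i$. Prepare $|X_i\rangle|Y_i\rangle$, with the other registers maximally mixed.
3. For $i\in\mathcal J$, prepare $\mathrm{tr}_W\tau_{Z_i}$.
4. Apply the partially transposed measurement.

Condition on $\mathcal J$ and $Z_{\mathcal J}$. The remaining triples are independent copies of the classical source, and $(F,M,M')$ is generated from their $X$ and $Y$ components by a channel.

Let $d_0\equiv2^{L_0}d^{2L}$. Each state prepared in step 3 is at most $d_0$ times the maximally mixed state. Replacing these states by maximally mixed ones gives, for every $(x,y)$, a product state between the two parties. Its outcome probabilities have the form $\alpha(f,k|x)\beta(f,k'|y)$ and sum to one. Hence (14) holds with $\lambda=|\mathcal J|\log d_0$.

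Apply Lemma 4, average over $(\mathcal J,Z_{\mathcal J})$, and use $H(\mathcal J)=nh(\varepsilon)$. This gives
$$H(M|Z^n,F)\le nh(\varepsilon)+2H(M|M')+\frac{n\ell}m\bigl(1700+100\,\varepsilon\log d_0\bigr).$$
For fixed $m$ and $\ell$, we have $\varepsilon=O(d^{-1/2})$ and $\log d_0=O(\log d)$. Thus (6) yields (13) for large $d$. The statement about one qubit follows by summing over $j$, as in the proof of (10). ∎

## VIII. Conclusion

We proved that the two-way secret key capacity and the two-way distillable key are lockable. We also proved that the bound (11) does not approximate the capacity within any constant factor. One collision estimate for hash functions gives both the secrecy of the unlocked key and the eavesdropper's decoder in the converse.

Problem 25 of [7] also asks whether two-way distillable *entanglement* is lockable. Our states have positive partial transpose, so they do not answer that question. The conjecture of [15] for its particular binary source is not decided here either.

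## Appendix

### A. Proof of Lemma 1

Fix $G_0$ and $S_t=s$. For each $t'\subset t$, at most $q^{3m|t'|}$ elements of $\mathcal G$ differ from $s$ in exactly the blocks of $t'$. By (5), each of them has the same hash values as $s$ with probability $q^{-3m|t'|}$.

The list of elements of $\mathcal G$ consistent with the hash values thus has expected size at most $2^{|t|}\le2^n$. The conditional entropy is at most the expected logarithm of this size. Jensen's inequality completes the proof. ∎

### B. Proof of Lemma 2

First let $N=1$. Put $\gamma\equiv m\ell/2-r$, so that $\gamma\ge m\ell/4\ge r$. Let $\mathcal A$ be the set of values of $\boldsymbol a$ with probability at most $2^\gamma q^{-m}$, and define $\mathcal U$ similarly for $\boldsymbol u$. The complement of $\mathcal A$ has uniform measure at most $2^{-\gamma}$. By (3),
$$\Pr(\boldsymbol a\notin\mathcal A)\le\frac{\mathrm{def}(\boldsymbol a)+1}\gamma,$$
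and the same bound holds for $\boldsymbol u$.

Let $Q$ be the product of the distributions of $(\boldsymbol a,b)$ and $(\boldsymbol u,c)$. Define
$$\mathcal E\equiv\{\boldsymbol a\in\mathcal A,\ \boldsymbol u\in\mathcal U,\ b+c=[\langle\boldsymbol a,\boldsymbol u\rangle]_r\}.$$
Expanding the last condition in characters gives
$$Q(\mathcal E)=2^{-r}\sum_{\nu\in\{0,1\}^r}\ \sum_{\boldsymbol a\in\mathcal A,\,\boldsymbol u\in\mathcal U}\phi_\nu(\boldsymbol a)\,\phi'_\nu(\boldsymbol u)\,(-1)^{\nu\cdot[\langle\boldsymbol a,\boldsymbol u\rangle]_r}.$$
Here $\phi_\nu(\boldsymbol a)\equiv\sum_bP(\boldsymbol a,b)(-1)^{\nu\cdot b}$, and $\phi'_\nu$ is defined in the same way from $(\boldsymbol u,c)$. Their restrictions to $\mathcal A$ and $\mathcal U$ have squared Euclidean norm at most $2^\gamma q^{-m}$.

The inner sum is at most 1 for $\nu=0$. For $\nu\ne0$, the full $q^m\times q^m$ sign matrix has orthogonal rows, and hence operator norm $q^{m/2}$. The inner sum is then at most $2^\gamma q^{-m/2}=2^{-r}$ in absolute value. Thus $Q(\mathcal E)\le2^{1-r}$, and (3) gives
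$$
\begin{aligned}
I(\boldsymbol a,b;\boldsymbol u,c)&\ge(r-1)P(\mathcal E)-1\\
&\ge r-2-\frac r\gamma\bigl[\mathrm{def}(\boldsymbol a)+\mathrm{def}(\boldsymbol u)+2\bigr]\\
&\ge r-4-\frac{4r}{m\ell}\,\mathrm{def}(\boldsymbol a,\boldsymbol u,b).
\end{aligned}
$$

For general $N$, the chain rule gives
$$I(\boldsymbol a^N,b^N;\boldsymbol u^N,c^N)\ge\sum_{i=1}^NI(\boldsymbol a_i,b_i;\boldsymbol u_i,c_i\mid\boldsymbol a^{i-1},\boldsymbol u^{i-1},b^{i-1}).$$
Apply the case $N=1$ to each conditional distribution, and add the deficiencies by (1). ∎

### C. Proof of Lemma 4

We first need an estimate for a symbol selected by a nearly fair coin.

**Lemma 6.** For random variables $\xi\in\mathbb F$ and $\chi\in\{0,1\}$,
$$\mathrm{def}(\xi)\le4\Pr(\chi=1)\,\mathrm{def}(\xi|\chi=1)+6\ell\,\mathrm{def}(\chi|\xi)+12,$$
where the first term is zero if $\Pr(\chi=1)=0$.

*Proof.* Write $\mathrm{def}(\xi)=\sum_xp(x)\log(qp(x))$. Call $x$ bad if $\Pr(\chi=1|\xi=x)<1/4$. Since $1-h(1/4)>1/6$, the bad values have total probability at most $6\,\mathrm{def}(\chi|\xi)$. Their contribution to the sum is at most $\ell$ times this probability.

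Let $p_1$ be the distribution of $\xi$ given $\chi=1$. Every other $x$ satisfies $p(x)\le4\Pr(\chi=1)p_1(x)$. These values contribute at most
$$4\Pr(\chi=1)\sum_xp_1(x)\bigl[2+\max\{\log(qp_1(x)),0\}\bigr].$$
The negative terms of $\sum_xp_1(x)\log(qp_1(x))$ sum to at least $-(\log e)/e>-1$. The displayed expression is therefore at most $4\Pr(\chi=1)[\mathrm{def}(\xi|\chi=1)+3]$. ∎

We now prove Lemma 4. The matrices $A^n$ are independent of $(X^n,Y^n,F,M,M')$.

*Step 1: Coordinates that the eavesdropper can decode.* For $t\subset[n]$, let $p(s_t)$ be the conditional probability of $S_t=s_t$ given the realized value of $(R^n,F)$, with $p(s_\emptyset)\equiv1$. Define
$$T\equiv\arg\max_{t\subset[n]}\ q^{3m|t|}\,p(S_t),$$
breaking ties by a fixed order. Then $T$ is a function of $(X^n,Y^n,F)$. Put
$$G\equiv(F,T,X_T,Y_T),\qquad N\equiv n-|T|.$$

Let $\mathcal G$ be the set of all $s_T$ such that $p(s_T)>0$ and
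$$p(s_T)\ge q^{-3m|t'|}\,p(s_{T\setminus t'})\quad\text{for every }t'\subset T.$$
This set is determined by $(R^n,F,T)$, and it contains $S_T$ by the choice of $T$. Summing the defining inequality shows that at most $q^{3m|t'|}$ of its elements share a value on $T\setminus t'$. Lemma 1 gives $H(S_T|Z^n,F,T)\le n$. Since $H(T)\le n$, we obtain
$$H(M|Z^n,F)\le2n+H(M|G).\tag{16}$$

In the remaining steps, the symbols $S,W,\boldsymbol a,\boldsymbol u,b,\boldsymbol a',\boldsymbol u'$ without a time index denote the tuples over $[n]\setminus T$. We write $V\equiv(\boldsymbol a,\boldsymbol u,b)$.

*Step 2: The deficiency of $S$.* Comparing $T$ with $[n]$ gives $p(S_{[n]})/p(S_T)\le q^{-3mN}$. Let
$$\varphi_t\equiv\Pr(T=t\mid S_t,R^n,F).$$
The conditional probability of the realized $S$ given $(G,R^n)$ is $p(S_{[n]})/[p(S_T)\varphi_T]$. Each $t$ contributes at most 1 to $\mathbb E[1/\varphi_T]$, so Jensen's inequality gives $\mathbb E\log(1/\varphi_T)\le n$. Hence $H(S|G,R^n)\ge3m\ell\,\mathbb EN-n$. Since $S$ has $(3m+1)\ell N$ bits,
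$$\mathrm{def}(S|G,R^n)\le(\ell+1)n.\tag{17}$$

*Step 3: Two bounds on mutual information.* Let $P$ be the distribution of $(T,X^n,Y^n,F,M,M')$. By (14), the following is also a probability distribution:
$$Q(t,x,y,f,k,k')\equiv2^{-n}\prod_{i\in t}\mu_{XY}(x_i,y_i)\prod_{i\notin t}\mu_X(x_i)\mu_Y(y_i)\cdot\alpha(f,k|x)\beta(f,k'|y).$$
Under $Q$, the pairs $(X^n,M)$ and $(Y^n,M')$ are conditionally independent given $G$. On the support of the source, $\mu_{XY}=q\,\mu_X\mu_Y$. Thus $P/Q\le2^{n+\lambda}q^N$, and (4) gives
$$I(X^n,M;Y^n,M'|G)\le\ell\,\mathbb EN+n+\lambda.\tag{18}$$

Now modify $Q$ by using $\mu_{XY}$ at every index. Under this distribution, $\boldsymbol a'$ and $\boldsymbol u'$ are conditionally independent given $(G,V)$, and $P/Q\le2^{n+\lambda}$. Therefore
$$I(\boldsymbol a';\boldsymbol u'|G,V)\le n+\lambda.\tag{19}$$

*Step 4: The deficiency of $W$.* Knowing $(G,R^n)$ and the components of $S$ other than $\boldsymbol a',\boldsymbol u'$ is the same as knowing $(G,V,W)$. Hence (1) and (17) give
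$$\mathrm{def}(\boldsymbol a',\boldsymbol u'|G,V,W)\le(\ell+1)n.$$
Apply Lemma 2 with $r=m$ to the pairs $(\boldsymbol a',W)$ and $(\boldsymbol u',0)$, conditionally on $(G,V,W)$. The fixed string $W$ adds $mN$ to the deficiency. We obtain
$$I(\boldsymbol a';\boldsymbol u'|G,V,W)\ge(m-4)\,\mathbb EN-\frac4\ell(\ell+1+m)n\ge m\,\mathbb EN-13n.$$
By (19), the left side is at most $n+\lambda+H(W|G,V)$. Thus
$$\mathrm{def}(W|G,V)\le14n+\lambda.\tag{20}$$

*Step 5: The deficiency of $V$.* Fix $G=g$, and list the $(2m+1)N$ field symbols of $V$ as $\xi_1,\xi_2,\dots$. Let $\chi_j$ be the indicator that $\xi_j$ is placed in $S$. It is a function of $R^n$. Define
$$e_j\equiv\Pr(\chi_j=1|G=g)\;\mathrm{def}(\xi_j\mid\xi^{j-1},\chi_j=1,G=g).$$

Given $R^n$, the symbols with $\chi_j=0$ are fixed and the others are components of $S$. Apply (1) to the latter and average over $R^n$. In the $j$th term, use (2) to replace the conditioning on $R^n$ by conditioning on $\chi_j=1$. This gives
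$$\sum_je_j\le\mathrm{def}(S|R^n,G=g).\tag{21}$$

If $\xi_j$ is a component of $b$, then $\chi_j=1$ always, and $\mathrm{def}(\xi_j|\xi^{j-1},G=g)=e_j$. For each of the other $2mN$ symbols, apply Lemma 6 conditionally on $\xi^{j-1}$ and then use (2):
$$\mathrm{def}(\xi_j|\xi^{j-1},G=g)\le4e_j+6\ell\,\mathrm{def}(\chi_j|V,G=g)+12.$$
These $2mN$ indicators are the bits of $W$ and their complements. By (1) and (2), their deficiencies sum to at most $2\,\mathrm{def}(W|V,G=g)$.

Sum over $j$, average over $g$, and use (17), (20) and (21). We obtain
$$
\begin{aligned}
\mathrm{def}(V|G)&\le4(\ell+1)n+12\ell(14n+\lambda)+24mn\\
&\le200\ell n+12\ell\lambda.
\end{aligned}\tag{22}
$$

*Step 6: The entropy of the key.* The chain rule gives
$$I(X^n,M;Y^n,M'|G)\ge H(M|G)-H(M|M')+I(X^n;Y^n|G,M).$$
Apply Lemma 2 with $r=\ell$ to the coordinates outside $T$, conditionally on $(G,M)$. Together with (2), it gives
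$$I(X^n;Y^n|G,M)\ge(\ell-4)\,\mathbb EN-\frac4m\bigl[\mathrm{def}(V|G)+H(M|G)\bigr].$$
When these two inequalities are combined with (18), the terms $\ell\,\mathbb EN$ cancel. By (22),
$$\Bigl(1-\frac4m\Bigr)H(M|G)\le H(M|M')+5n+\lambda+\frac\ell m(800n+48\lambda).$$
Since $m\ge8$, the factor on the left is at least $1/2$. Substituting into (16) gives
$$H(M|Z^n,F)\le2H(M|M')+12n+2\lambda+\frac\ell m(1600n+96\lambda).$$
The lemma follows because $\ell\ge m$. ∎

### D. Proof of Lemma 5

For (a), let $|\sigma_\zeta\rangle$ be a purification of $\sigma_\zeta$. Then
$$\sum_{z,\theta}\sqrt{\mu(z)2^{-L_0}}\;|\psi_{z,\theta}\rangle\,|\sigma_{(z,\theta)}\rangle\,|z,\theta\rangle$$
purifies $\overline\rho$. Trace out the $L$ pairs of $d$-dimensional registers held by the parties. The cross terms between different $(z,\theta)$ vanish, because the states $\sigma_\zeta$ have orthogonal supports.

In each remaining term, the outcome $(\widehat x,y)$ has probability $\mu(\widehat x,y|z)$, and the state of the purifying system depends only on $(z,\theta)$. Averaging that state over $\theta$ defines $\kappa_z$. All purifications are related by isometries on the purifying system, so (a) follows.

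For (b), we have $U^\Gamma=\sum_{i,j}(-1)^{i\cdot j}|ii\rangle\langle jj|$, and hence $|U^\Gamma|=\sqrt d\,\Pi$. We also have
$$2^{-L_0}\sum_\theta\psi_{z,\theta}^\Gamma=\mu_z,\qquad\|\psi_{z,\theta}^\Gamma\|_\infty\le\|\psi_{z,\theta}^\Gamma\|_2=1.$$
Expand the tensor product defining $\sigma_{(z,\theta)}^\Gamma$. Its identity term contributes $\mu_z\otimes I/d^{2L}$ to $\rho_z^\Gamma$. The remainder $\Delta_z$ is the average over $\theta$ of
$$d^{-2L}\sum_{\emptyset\ne t\subset[L]}\pm\,\psi_{z,\theta}^\Gamma\otimes\bigotimes_{j\in t}U_j^\Gamma,$$
where $U_j$ acts on the $j$th pair and identity factors are omitted.

Each summand is Hermitian, with absolute value at most $I\otimes\bigotimes_{j\in t}\sqrt d\,\Pi_j$. Summing over $t$ gives $\Delta_z\ge-\omega$. Moreover, $\mathrm{tr}\,\Delta_z=0$ and $\omega^\Gamma=\omega$. Hence $\tau_z\equiv(\Delta_z+\omega)/\eta$ is a state satisfying (b). ∎
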